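\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{GrowthTheorem}{Growth Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mel}{\mathcal{M}}

\title{Polynomial Vector Fields with $n^{4-o(1)}$ Limit Cycles\\ Obtained by Convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct planar polynomial vector fields of degree at most $n$ with $n^{4-o(1)}$ hyperbolic limit cycles. This improves the lower bound of order $n^2\log n$ for the Hilbert numbers and disproves Lloyd's conjecture that they are $O(n^3)$. The cycles come from piecewise smooth data on a cylinder, with discontinuity locus a rectangular grid. Regularization by convolution turns these data into a rational differential equation, which we realize in a blow-up chart along an algebraic oval. A real linear code with many disjoint recovery sets makes the zeros of one trigonometric polynomial appear many times in the displacement function.
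\end{abstract}

\section{Introduction}

Consider a real polynomial vector field
\[
X=X_1(x,y)\frac{\partial}{\partial x}+X_2(x,y)\frac{\partial}{\partial y},\qquad \deg X_1,\ \deg X_2\le n .
\]
A \emph{limit cycle} of $X$ is an isolated periodic orbit. It is \emph{hyperbolic} if its return map has derivative different from $1$. The \emph{Hilbert number} $H(n)\in\mathbb N\cup\{\infty\}$ is the supremum of the number of limit cycles over all such $X$.

The second part of Hilbert's sixteenth problem asks for $H(n)$; see \cite{Il} for its history. A central question is how fast this number grows. In his thirteenth problem, Smale \cite{Sm} asks whether $H(n)\le n^q$ for a universal constant $q$, and Lloyd \cite{Ll} conjectured that
\begin{equation}\label{lloyd}
H(n)=O(n^3).
\end{equation}

Lower bounds of order $n^2$, which is the order of the number of coefficients of $X$, go back to Otrokov \cite{Ot}. In 1995, Christopher and Lloyd \cite{CL} obtained the order $n^2\log n$. Their estimate was refined by Li, Chan and Chung \cite{LCC}, by Han and Li \cite{HL}, and by \'Alvarez, Coll, De Maesschalck and Prohens \cite{ACDP}. To our knowledge, no lower bound of higher order has been proved.

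Our starting point is an idea from piecewise smooth dynamics. Buzzi, Panazzolo and da Silva \cite{BPS} regularize by convolution a vector field whose discontinuity locus has normal crossings, and they study the result in the charts of a blowing-up. For piecewise constant data and a suitable product kernel, they find an explicit polynomial system of low degree in the core of the family chart, and this system can have limit cycles. Discontinuous data, which are easy to design, thus produce algebraic dynamics of controlled degree.

We apply this principle on a cylinder, to data which are discontinuous along $J$ vertical lines and $L$ horizontal circles, and which are given on the pieces by affine functions and trigonometric polynomials of degree $D$. The kernels are chosen so that the regularized equation is rational on the whole cylinder. We then carry this equation to the plane by a blow-up chart along an oval, at the price of a degree of order $\sqrt{L(D+J)}$. What remains is a combinatorial problem, which we solve with an error-correcting code over $\R$. The outcome is the following.

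\begin{GrowthTheorem}
There are constants $C$ and $n_0$ such that, for every $n\ge n_0$, some real planar polynomial vector field of degree at most $n$ has at least
\[
n^4\exp\!\big(-C(\log n)^{3/4}\log\log n\big)
\]
nested hyperbolic limit cycles.
\end{GrowthTheorem}

In particular, $H(n)/n^{\alpha}\to\infty$ for every $\alpha<4$. Hence \eqref{lloyd} is false, and an exponent $q$ as in Smale's problem, if there is one, satisfies $q\ge4$. The proof uses only standard facts on convolutions and on the dependence of solutions of differential equations on parameters.

\subsection{Related work}

The construction of \cite{CL} also makes one family of cycles appear several times, by pulling back under $(x,y)\mapsto(x^2,y^2)$. A polynomial map of degree $d$ produces at most $d^2$ copies and multiplies the degree by about $d$, so this kind of copying does not by itself beat quadratic growth. The logarithm in \cite{CL} comes from new cycles created along the folds. Our copies are produced by linear identities among translates of a function, and they are much cheaper.

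Periodic scalar equations are a classical source of planar limit cycles, and Lins Neto \cite{LN} showed that Abel equations can have arbitrarily many periodic solutions. Huzak and Kristiansen \cite{HK} obtained arbitrarily many limit cycles in Sotomayor--Teixeira regularizations \cite{ST} of piecewise polynomial systems by varying the transition function. Here the two kernels are fixed, and the issue is to keep track of the degree. From \cite{BPS} we take the method, but no theorem: our kernels do not have compact support, and we prove directly the limits that we need.

\smallskip
\noindent\emph{Relation with coding theory.}
Codes in which each message symbol can be recovered from many disjoint small sets of coordinates are studied as locally decodable codes \cite{KT}, batch codes \cite{IKOS} and private information retrieval codes \cite{FVY}. Over finite fields, such codes of high rate are known \cite{KSY}, but we need real coefficients. Our code follows the pattern of the matching vector codes (see \cite{DGY}), in which a sum of characters along a subgroup isolates one symbol. It combines Behrend's sphere argument \cite{Be} with an expansion in digits. The example of subsection~\ref{ss-four} uses the code $(a,b,a+b)$, which is the basic example of \cite{IKOS}.

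\subsection{Overview of the paper}

Section~\ref{s-ex} illustrates the mechanism on two informal examples. In Section~\ref{s-conv} we define \emph{reading schemes}, attach piecewise smooth data to each scheme, and count the periodic solutions of the regularized equation. In Section~\ref{s-plane} we pass from the cylinder to the plane. In Section~\ref{s-code} we construct efficient schemes and prove the Growth Theorem. Section~\ref{s-further} contains further consequences and describes the limit of the method.

\section{Some examples on the cylinder}\label{s-ex}

This section is only motivation, and it is not used in the proofs. Throughout the paper $\T=\R/2\pi\Z$, and $(u,\xi)$ are coordinates on $\T\times\R$.

\subsection{Reading a polynomial along a circle}

Let $f$ be a trigonometric polynomial and consider the formal equation
\[
\frac{d\xi}{du}=-1+\mu f(u)\,\delta_0(\xi),
\]
where $\delta_0$ is the Dirac mass. For $\mu=0$, the orbit $\xi=t-u$ meets the circle $\xi=0$ at $u=t$. To first order in $\mu$, it is displaced there by $\mu f(t)$. We say that the orbit \emph{reads} $f$ at $t$.

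Now take $L$ horizontal circles, carrying polynomials $f_1,\dots,f_L$, and let all orbits jump by a common amount on each of finitely many vertical lines. The jumps can be chosen so that the unperturbed orbits close up, and so that a given thin band of orbits meets a given circle at a given time. The displacement of the band after one turn is then a sum $\mu\sum f_i(u+t)$ over prescribed pairs $(i,u)$, where $t$ labels the orbits in the band.

There is one real constraint. Distinct orbits do not meet, so a pair $(i,u)$ can serve only one band.

\subsection{Four readings from three circles}\label{ss-four}

Let $B$ be a trigonometric polynomial of degree $D$ with $2D$ simple zeros very close to $0$. Putting $f_i=B$ on every circle gives $L$ bands with $2D$ periodic orbits each. One can do better. Set
\[
f_1(u)=B(u),\qquad f_2(u)=B(u-1),\qquad f_3=f_1+f_2 .
\]
Then
\[
B(t)=f_1(t)=f_3(t)-f_2(t)=f_2(1+t)=f_3(1+t)-f_1(1+t).
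\]
These four expressions use six distinct pairs $(i,u)$. So, if we disregard the signs, three circles serve four bands. In Section~\ref{s-code} we iterate a much stronger identity of this type, in which no signs occur.

\section{Regularization by convolution}\label{s-conv}

\subsection{Reading schemes}

A \emph{translation operator} is a linear operator on functions on $\T$ of the form
\[
(TB)(u)=\sum_v a_v\,B(u-v),
\]
where the sum is finite and $a_v\in\R$. Such an operator preserves the space of real trigonometric polynomials of degree at most $D$.

\begin{Definition}\label{def-scheme}
A \emph{reading scheme} of type $(L,R,w)$ consists of translation operators $T_1,\dots,T_L$ and pairwise disjoint sets
\[
W_1,\dots,W_R\subset\{1,\dots,L\}\times\T,
\]
each with at most $w$ elements, such that
\begin{equation}\label{reading}
\sum_{(i,u)\in W_\nu}(T_iB)(u+t)=B(t)
\end{equation}
for every function $B$, every $t\in\T$ and every $\nu$. The elements $(i,u)$ of $\bigcup_\nu W_\nu$ are the \emph{terminals}, and $u$ is the \emph{position} of the terminal. The scheme is \emph{separated} if the positions of the terminals are nonzero and pairwise distinct.
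\end{Definition}

\begin{Lemma}\label{lem-sep}
If there is a reading scheme of type $(L,R,w)$, then there is a separated one.
\end{Lemma}

\begin{proof}
Given $o_1,\dots,o_L\in\T$, replace $T_iB$ by $(T_iB)(\,\cdot-o_i)$, and replace each terminal $(i,u)$ by $(i,u+o_i)$. This preserves \eqref{reading} and the disjointness of the $W_\nu$. Distinct terminals with the same index $i$ still have distinct positions. The remaining requirements exclude finitely many values of each $o_i$ and of each difference $o_i-o_{i'}$, $i\ne i'$, so they can be met.
\end{proof}

\begin{Definition}\label{def-type}
An \emph{equation of bidegree} $(D,L)$ is a differential equation
\begin{equation}\label{rational-eq}
\frac{d\rho}{du}=\rho\,\frac{A(u,\rho)}{S(u,\rho)},\qquad (u,\rho)\in\T\times(0,\infty),
\end{equation}
where $S>0$ on $\T\times(0,\infty)$, and where $A$ and $S$ are polynomials of degree at most $L$ in $\rho$ whose coefficients are real trigonometric polynomials of degree at most $D$ in $u$. A $2\pi$-periodic solution is \emph{hyperbolic} if the time-$2\pi$ map has derivative different from $1$ at its initial point.
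\end{Definition}

The rest of this section proves the following statement.

\begin{Proposition}\label{prop-cyl}
Suppose that there is a reading scheme of type $(L,R,w)$, and let $D\ge Rw$ be an integer. Then some equation of bidegree $(2D,2L)$ has at least $2RD$ hyperbolic periodic solutions.
\end{Proposition}

\subsection{The piecewise smooth data}

By Lemma~\ref{lem-sep}, we may assume that the scheme is separated. It has $J\le Rw\le D$ terminals. List them as $(i(j),u_j)$, with $0<u_1<\dots<u_J<2\pi$, and let $\nu(j)$ be the index for which $(i(j),u_j)\in W_{\nu(j)}$. Choose
\[
0=s_0<u_1<s_1<u_2<\dots<u_J<s_J=2\pi,\qquad I_j=(s_{j-1},s_j),
\]
and choose $0<\delta<1$ such that $[u_j-2\delta,u_j+2\delta]\subset I_j$ for all $j$.

Only now do we choose $B$. Take distinct points $t_1,\dots,t_{2D}\in(-\delta,\delta)$ and put
\[
B(t)=\prod_{l=1}^{2D}\sin\frac{t-t_l}{2},\qquad f_i=T_iB .
\]
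The functions $B$ and $f_i$ are real trigonometric polynomials of degree at most $D$, and each $t_l$ is a simple zero of $B$.

Set $h_\nu=10\nu$ for $1\le\nu\le R$, and $\xi_i=10Ri$ for $1\le i\le L$. The numbers $\xi_i-h_\nu$ attached to distinct pairs $(i,\nu)$ differ by at least $10$. Define two piecewise smooth functions by
\begin{align}
\psi(u)&=\xi_{i(j)}-h_{\nu(j)}+u_j-u\qquad\text{for }u\in I_j,\label{psi}\\
G(u,\xi)&=\sum_{i=1}^L f_i(u)\,\mathbf 1_{\{\xi>\xi_i\}} .\notag
\end{align}
Their discontinuities lie on the grid formed by the lines $u=s_j$ and the circles $\xi=\xi_i$. We regard $\psi$ as a function on $\T$, and write $\gamma_j$ for its jump at $s_j$, $1\le j\le J$.

\subsection{The regularized equation}

In the variable $u$ we use the Poisson kernel, and in the variable $\xi$ the logistic kernel:
\[
\Pi_\sigma(u)=\frac1{2\pi}\,\frac{\sinh\sigma}{\cosh\sigma-\cos u},\qquad
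K_\eps(\xi)=\frac1\eps K\Big(\frac\xi\eps\Big),\quad K(s)=\frac{e^s}{(1+e^s)^2},
\]
with $\sigma,\eps>0$. Both are positive and have integral $1$, on $\T$ and on $\R$ respectively. Let $\psi_\sigma=\Pi_\sigma*\psi$, and let $G_\eps$ be the convolution of $G$ with $K_\eps$ in the variable $\xi$. Since $\psi'=-1+\sum_j\gamma_j\delta_{s_j}$ as a distribution on $\T$, we have
\[
\psi_\sigma'(u)=-1+\sum_{j=1}^J\gamma_j\,\Pi_\sigma(u-s_j),\qquad
\partial_\xi G_\eps(u,\xi)=\sum_{i=1}^L f_i(u)K_\eps(\xi-\xi_i).
\]
The \emph{regularized equation}, with parameter $\mu\in\R$, is
\begin{equation}\label{reg-eq}
\frac{d\xi}{du}=\psi_\sigma'(u)+\mu\,\partial_\xi G_\eps(u,\xi).
\end{equation}

\begin{Lemma}\label{lem-rational}
In the variable $\rho=e^{\xi/\eps}$, equation \eqref{reg-eq} has bidegree $(2D,2L)$.
\end{Lemma}

\begin{proof}
With $\rho_i=e^{\xi_i/\eps}$ we have $K_\eps(\xi-\xi_i)=\eps^{-1}\rho\rho_i/(\rho+\rho_i)^2$. Moreover $d\rho/du=\eps^{-1}\rho\,d\xi/du$. Put
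\[
S(u,\rho)=\prod_{j=1}^J\big(\cosh\sigma-\cos(u-s_j)\big)\prod_{i=1}^L(\rho+\rho_i)^2>0,
\]
and let $A$ be the product of $S/\eps$ with the right-hand side of \eqref{reg-eq}. Both $A$ and $S$ are polynomials of degree at most $2L$ in $\rho$. Their coefficients have trigonometric degree at most $J+D\le 2D$.
\end{proof}

\subsection{Periodic solutions}

The substitution $\xi=h+\psi_\sigma(u)$ turns \eqref{reg-eq} into
\begin{equation}\label{averaged}
\frac{dh}{du}=\mu\sum_{i=1}^L f_i(u)\,K_\eps\big(h+\psi_\sigma(u)-\xi_i\big).
\end{equation}
The right-hand side is smooth and bounded, so the time-$2\pi$ map $\Phi_\mu$ is defined on $\R$. The quotient $(\Phi_\mu(h)-h)/\mu$ extends smoothly to $\mu=0$, where it equals
\[
\Mel_{\eps,\sigma}(h)=\sum_{i=1}^L\int_0^{2\pi}f_i(u)\,K_\eps\big(h+\psi_\sigma(u)-\xi_i\big)\,du .
\]
Let $\Mel_\eps$ denote the same expression with $\psi$ in place of $\psi_\sigma$.

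\begin{Lemma}\label{lem-limits}
\begin{enumerate}
\item[(a)] For fixed $\eps$, we have $\Mel_{\eps,\sigma}\to\Mel_\eps$ in $C^1(\R)$ as $\sigma\to0$.
\item[(b)] For each $\nu$, we have $\Mel_\eps(h_\nu+\cdot\,)\to B$ in $C^1([-\delta,\delta])$ as $\eps\to0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) holds because $K_\eps$ and $K_\eps'$ are Lipschitz and $\psi_\sigma\to\psi$ in $L^1(\T)$.

For (b), let $|t|\le\delta$ and $u\in I_j$. By \eqref{psi},
\[
h_\nu+t+\psi(u)-\xi_i=(u_j+t-u)+\big[(\xi_{i(j)}-h_{\nu(j)})-(\xi_i-h_\nu)\big].
\]
If $(i,\nu)\ne(i(j),\nu(j))$, the absolute value of this number is at least $10-2\pi-1>1$. The functions $K_\eps$ and $K'_\eps$ tend to $0$ on $\{|s|\ge\delta\}$, both uniformly and in $L^1$. Therefore
\[
\Mel_\eps(h_\nu+t)=\sum_{j:\,\nu(j)=\nu}\ \int_{I_j}f_{i(j)}(u)\,K_\eps(u_j+t-u)\,du+o(1),
\]
where $o(1)$ refers to the norm of $C^1([-\delta,\delta])$.

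For $u\in\R\setminus I_j$ we have $|u_j+t-u|\ge\delta$. So each integral may be extended to $\R$ with an error of the same kind. In the blow-up coordinate $s=(u_j+t-u)/\eps$, the extended integral is
\[
\int_\R f_{i(j)}(u_j+t-\eps s)\,K(s)\,ds,
\]
and this tends to $f_{i(j)}(u_j+t)$ in $C^1$. By \eqref{reading}, the sum of these limits is $B(t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-cyl}]
Simple zeros persist under $C^1$-small perturbations. By Lemma~\ref{lem-limits}(b), we can fix $\eps$ so that $\Mel_\eps$ has at least $2D$ simple zeros in each of the $R$ disjoint intervals $(h_\nu-\delta,h_\nu+\delta)$. By part (a), we can then fix $\sigma$ so that $\Mel_{\eps,\sigma}$ has the same property. Finally, for small $\mu\neq0$, the function $(\Phi_\mu(h)-h)/\mu$ has at least $2RD$ simple zeros. They give distinct hyperbolic periodic solutions of \eqref{averaged}, hence of \eqref{reg-eq}. Lemma~\ref{lem-rational} completes the proof.
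\end{proof}

\section{From the cylinder to the plane by a blowing-up}\label{s-plane}

In this section we show that the planar degree needed to realize an equation of bidegree $(D,L)$ is only of order $\sqrt{DL}$.

\subsection{Polynomials on an oval}

Fix an integer $d\ge2$, and put
\[
Y=y-x^d,\qquad Q=x^2+Y^2-1 .
\]
The map $(x,y)\mapsto(x,Y)$ is a polynomial automorphism of the plane. Thus $\{Q=0\}$ is a smooth oval, parametrized by
\begin{equation}\label{oval}
x=\cos u,\qquad y=\cos^d u+\sin u .
\end{equation}
The next lemma is a version of Kronecker's substitution $y=x^d$.

\begin{Lemma}\label{lem-kron}
Every real trigonometric polynomial $a(u)$ of degree at most $D$ is the restriction to \eqref{oval} of a real polynomial $\tilde a(x,y)$ of degree at most $D/d+2d$.
\end{Lemma}

\begin{proof}
For $0\le l\le D$, write $l=\alpha+d\beta$ with $0\le\alpha<d$, and put $e_l=x^\alpha y^\beta$. Since $d\ge2$, the restriction of $e_l$ to the oval is $\cos^l u$ plus a trigonometric polynomial of degree less than $l$. Consequently the restriction of $Ye_l$ is $\sin u\cos^l u$ plus a trigonometric polynomial of degree at most $l$.

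For $l\ge1$, the functions $\cos^l u$ and $\sin u\cos^{l-1}u$ span the trigonometric polynomials of degree at most $l$ modulo those of lower degree. By induction on $l$, the restrictions of $e_0,\dots,e_D$ and $Ye_0,\dots,Ye_{D-1}$ span all trigonometric polynomials of degree at most $D$. Each of these polynomials has degree at most $D/d+2d$.
\end{proof}

\subsection{The family chart}

\begin{Proposition}\label{prop-plane}
Let $D\ge L\ge1$. Suppose that an equation of bidegree $(D,L)$ has $N$ hyperbolic periodic solutions. Then some planar polynomial vector field of degree at most $15\sqrt{DL}$ has at least $N$ nested hyperbolic limit cycles.
\end{Proposition}

\begin{proof}
Take $d=\lfloor\sqrt{D/L}\rfloor+1$, so that $d\ge2$ and $\sqrt{D/L}<d\le2\sqrt{D/L}$. In \eqref{rational-eq}, write $A=\sum_{l\le L}a_l(u)\rho^l$ and $S=\sum_{l\le L}b_l(u)\rho^l$. For $\eta>0$, use Lemma~\ref{lem-kron} to define the polynomials
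\[
A_\eta=\sum_{l=0}^L\tilde a_l(x,y)\,(Q/\eta)^l,\qquad S_\eta=\sum_{l=0}^L\tilde b_l(x,y)\,(Q/\eta)^l .
\]
They have degree at most $D/d+2d+2dL$.

The rotation field and the radial field of the $(x,Y)$-plane are, in the coordinates $(x,y)$,
\[
V=-Y\frac{\partial}{\partial x}+\big(x-d\,x^{d-1}Y\big)\frac{\partial}{\partial y},\qquad
E=x\frac{\partial}{\partial x}+\big(Y+d\,x^d\big)\frac{\partial}{\partial y}.
\]
Their degrees are $2d-1$ and $d$. Set
\[
X_\eta=S_\eta\,V+\tfrac12\,Q\,A_\eta\,E .
\]
This polynomial vector field has degree at most
\[
D/d+(2L+5)d\ \le\ \sqrt{DL}+7L\cdot2\sqrt{D/L}\ =\ 15\sqrt{DL}.
\]

We now blow up the curve $\{Q=\eta=0\}$, and work in the family chart $Q=\eta\rho$. Explicitly,
\begin{equation}\label{chart}
x=\sqrt{1+\eta\rho}\,\cos u,\qquad Y=\sqrt{1+\eta\rho}\,\sin u .
\end{equation}
For $\eta>0$ this is a diffeomorphism from $\T\times(0,\infty)$ onto $\{Q>0\}$. Since $V(u)=1$, $V(Q)=0$, $E(u)=0$ and $E(Q)=2(1+Q)$, the field $X_\eta$ becomes
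\[
\dot u=\sum_l\tilde b_l(x,y)\,\rho^l,\qquad
\dot\rho=\rho\,(1+\eta\rho)\sum_l\tilde a_l(x,y)\,\rho^l,
\]
where $(x,y)$ is given by \eqref{chart}. This system is smooth in $(u,\rho,\eta)$ up to $\eta=0$. On the exceptional divisor $\eta=0$ it is
\[
\dot u=S(u,\rho),\qquad\dot\rho=\rho\,A(u,\rho).
\]

Fix a compact annulus in $\T\times(0,\infty)$ that contains the graphs of the $N$ given solutions in its interior. For small $\eta$ we have $\dot u>0$ on this annulus, and the equation for $d\rho/du$ converges in $C^1$ to \eqref{rational-eq} as $\eta\to0$. The $N$ hyperbolic periodic solutions therefore persist for small $\eta>0$. Their graphs are disjoint, and \eqref{chart} maps them to $N$ nested hyperbolic limit cycles of $X_\eta$.
\end{proof}

Propositions~\ref{prop-cyl} and~\ref{prop-plane} together give the following reduction.

\begin{Corollary}\label{cor-reduction}
Suppose that there is a reading scheme of type $(L,R,w)$ with $L\le Rw$, and put $D=Rw$. Then some planar polynomial vector field of degree at most $30\sqrt{DL}$ has at least $2RD$ nested hyperbolic limit cycles.
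\end{Corollary}

\section{Construction of the reading schemes}\label{s-code}

By Corollary~\ref{cor-reduction}, we need schemes in which $R$ exceeds a high power of $Lw$. Throughout this section $c\ge3$ is an integer, and
\[
r=c^2,\qquad \lambda=r^r .
\]

\subsection{A real code with many disjoint recovery sets}

\begin{Lemma}\label{lem-code}
There are nonempty finite sets $P$ and $Z$, with $|P|\le\lambda^c$ and $|Z|\le\lambda^4|P|$, and real numbers $a(z,p)$, $z\in Z$, $p\in P$, with the following property. For each $p\in P$ there are pairwise disjoint sets $C_{p,1},\dots,C_{p,\lambda^c}\subset Z$, each with at most $\lambda^2$ elements, such that for all $s$ and all $p'\in P$,
\begin{equation}\label{decode}
\sum_{z\in C_{p,s}}a(z,p')=\begin{cases}1&\text{if }p'=p,\\0&\text{if }p'\ne p.\end{cases}
\end{equation}
\end{Lemma}

\begin{proof}
Put $q=r^c$ and $M=r^2q=r^{c+2}$. On $\{0,\dots,q-1\}^r$, the squared Euclidean norm takes at most $rq^2$ values. Let $P$ be one of its largest level sets. Then
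\[
r^{cr-2c-1}=\frac{q^r}{rq^2}\le|P|\le q^r=\lambda^c .
\]
Let $Z=(\Z/M\Z)^r\times\Z/M\Z$. Since $3c+3\le2r$,
\[
\frac{|Z|}{|P|}\le r^{(c+2)(r+1)-(cr-2c-1)}=r^{2r+3c+3}\le\lambda^4 .
\]

To each $p\in P$ we attach a character of $Z$,
\[
\chi_p(v,v_0)=\exp\Big(\frac{2\pi\sqrt{-1}}{M}\big(\langle v,p\rangle+v_0\big)\Big),
\]
whose kernel has $M^r$ elements. We also attach a subgroup. Expand the coordinates of $p$ in base $r$, so that
\[
p=\sum_{l=0}^{c-1}r^l\,p^{(l)},\qquad p^{(l)}\in\{0,\dots,r-1\}^r .
\]
Let $\Gamma_p\subset Z$ be generated by the $c$ elements $\big(p^{(l)},-\langle p^{(l)},p\rangle\big)$. Then
\[
|\Gamma_p|\le M^c=r^{r+2c}\le\lambda^2 .
\]

We claim that, for $p'\in P$, the character $\chi_{p'}$ is trivial on $\Gamma_p$ if and only if $p'=p$. Triviality means that $M$ divides $\langle p^{(l)},p'-p\rangle$ for every $l$. This clearly holds when $p'=p$. Conversely, suppose that it holds. These integers have absolute value at most $r(r-1)(q-1)<M$, so they all vanish. Multiplying by $r^l$ and summing over $l$ gives $\langle p,p'\rangle=|p|^2$. Since $|p'|=|p|$, we get $|p'-p|^2=0$. The claim follows.

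In particular $\Gamma_p\subset\ker\chi_p$. The number of cosets of $\Gamma_p$ in $\ker\chi_p$ is at least
\[
M^{r-c}=r^{c^3+c^2-2c}\ge r^{c^3}=\lambda^c .
\]
Let $C_{p,1},\dots,C_{p,\lambda^c}$ be distinct such cosets, and define
\[
a(z,p)=\frac{\operatorname{Re}\chi_p(z)}{|\Gamma_p|}.
\]
On $C_{p,s}$ the character $\chi_p$ equals $1$, which gives \eqref{decode} for $p'=p$. For $p'\ne p$, the character $\chi_{p'}$ is nontrivial on $\Gamma_p$, so its sum over any coset of $\Gamma_p$ is zero.
\end{proof}

\subsection{The inductive procedure}

We now alternate two operations: translating the operators of a scheme by generic amounts, and encoding them with Lemma~\ref{lem-code}. Write $k=|P|$.

\begin{Proposition}\label{prop-schemes}
For every integer $j\ge0$ there is a reading scheme of type
\[
\big(k\lambda^{4j},\ \lambda^{cj},\ \lambda^{2j}\big).
\]
\end{Proposition}

\begin{proof}
For $j=0$, let every $T_i$ be the identity and let $W_1=\{(1,0)\}$.

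Suppose that a scheme has been constructed for some $j$. By Lemma~\ref{lem-sep}, we may take it to be separated. Label its operators as $T_{\alpha,p}$, with $1\le\alpha\le\lambda^{4j}$ and $p\in P$. Define new translation operators by
\[
T'_{\alpha,z}=\sum_{p\in P}a(z,p)\,T_{\alpha,p},\qquad z\in Z .
\]
There are at most $k\lambda^{4(j+1)}$ of them, and we add zero operators to reach this number. For $1\le\nu\le\lambda^{cj}$ and $1\le s\le\lambda^c$, put
\[
W'_{\nu,s}=\big\{((\alpha,z),u)\ :\ ((\alpha,p),u)\in W_\nu\ \text{and}\ z\in C_{p,s}\ \text{for some }p\in P\big\}.
\]
These are $\lambda^{c(j+1)}$ sets, each with at most $\lambda^{2(j+1)}$ elements.

Consider an element $((\alpha,z),u)$ of one of them. Because the old scheme is separated, the position $u$ determines the old terminal $((\alpha,p),u)$, and hence $p$ and $\nu$. Because the sets $C_{p,s}$ are disjoint for fixed $p$, the point $z$ then determines $s$. So the sets $W'_{\nu,s}$ are pairwise disjoint, and each of their elements comes from exactly one old terminal.

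Finally, \eqref{decode} gives $\sum_{z\in C_{p,s}}T'_{\alpha,z}=T_{\alpha,p}$. Hence
\[
\sum_{((\alpha,z),u)\in W'_{\nu,s}}(T'_{\alpha,z}B)(u+t)
=\sum_{((\alpha,p),u)\in W_\nu}(T_{\alpha,p}B)(u+t)=B(t).\qedhere
\]
\end{proof}

\begin{Remark}
Without translations, $L$ operators could serve at most $L$ disjoint sets $W_\nu$. The gain comes from the separation step, which moves the different operators to different positions. After encoding, each new operator can be read at all the positions of its block.
\end{Remark}

\subsection{Proof of the Growth Theorem}

We restate the theorem before proving it.

\begin{GrowthTheorem}
There are constants $C$ and $n_0$ such that, for every $n\ge n_0$, some real planar polynomial vector field of degree at most $n$ has at least $n^4\exp\big(-C(\log n)^{3/4}\log\log n\big)$ nested hyperbolic limit cycles.
\end{GrowthTheorem}

\begin{proof}
Let $c\ge3$ and $j\ge3$, and take the scheme of Proposition~\ref{prop-schemes}. Since $k\le\lambda^c$ and $(c-2)j\ge c$,
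\[
L\le\lambda^{c+4j}\le\lambda^{(c+2)j}=Rw=D .
\]
By Corollary~\ref{cor-reduction}, there is a vector field of degree at most $n_j$ with at least $N_j$ nested hyperbolic limit cycles, where
\[
n_j=30\,\lambda^{c/2+(c+6)j/2},\qquad N_j=\lambda^{(2c+2)j}.
\]

Now let $n$ be large and choose $c=\lceil(\log n)^{1/4}\rceil$. Since $\log\lambda=2c^2\log c$, we have
\begin{equation}\label{loglambda}
c\log\lambda=O\big((\log n)^{3/4}\log\log n\big).
\end{equation}
In particular $n_3\le n$. Let $j\ge3$ be the largest integer with $n_j\le n$. The inequality $n<n_{j+1}$ reads
\[
\frac{(c+6)j}{2}\,\log\lambda>\log n-\log30-(c+3)\log\lambda .
\]
Therefore
\begin{align*}
\log N_j&=\Big(4-\frac{20}{c+6}\Big)\,\frac{(c+6)j}{2}\,\log\lambda\\
&\ge4\log n-\frac{20\log n}{c+6}-4\log30-4(c+3)\log\lambda .
\end{align*}
By the choice of $c$ and by \eqref{loglambda}, the last three terms are $O\big((\log n)^{3/4}\log\log n\big)$. This proves the theorem.
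\end{proof}

\begin{Remark}
A single value of $c$ is enough to disprove \eqref{lloyd}. For $c=15$ and $j\to\infty$, the number $N_j$ is a constant multiple of $n_j^{64/21}$, and $64/21>3$.
\end{Remark}

\section{Further consequences}\label{s-further}

\subsection{Open sets and Kolmogorov systems}

Hyperbolic limit cycles persist under small perturbations. So the conclusion of the Growth Theorem holds on a nonempty open set of vector fields of degree at most $n$, and in particular for some fields with integer coefficients.

It also holds, with a larger constant $C$, for Kolmogorov systems $\dot x=xF_1(x,y)$, $\dot y=yF_2(x,y)$, with all the cycles in the open positive quadrant. To see this, apply the theorem in degree $n-2$, translate the cycles into the quadrant, and multiply the field by $xy$.

\subsection{Rational equations on the cylinder}

An equation of bidegree $(D,L)$ depends on $O(DL)$ coefficients. The number of its periodic solutions can be almost the square of this.

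\begin{Corollary}
For every $\theta>0$ there are arbitrarily large integers $D$ such that some equation of bidegree $(D,L)$, with $L\le D^\theta$, has at least $D^{2-\theta}$ hyperbolic periodic solutions.
\end{Corollary}

\begin{proof}
Propositions~\ref{prop-cyl} and~\ref{prop-schemes} give an equation of bidegree $\big(2\lambda^{(c+2)j},\,2k\lambda^{4j}\big)$ with at least $2\lambda^{(2c+2)j}$ hyperbolic periodic solutions. Fix $c$ with $4/(c+2)<\theta$, and let $j\to\infty$.
\end{proof}

\subsection{The limit of the method}

In Corollary~\ref{cor-reduction} we have $R\le D$, and the bound on the degree is at least $\sqrt D$. The count $2RD$ is therefore at most of order $n^4$, and no better reading scheme can raise the exponent in that corollary. We prove no upper bound for $H(n)$, and the construction does not decide Smale's question of whether $H(n)$ is bounded by a power of $n$.

\end{document}
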